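# Arnold diffusion for generic real-analytic potentials, in every dimension and for all small ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that for a Baire-generic real-analytic potential $f$ on $\mathbb T^n$, every $\rho>0$ and *every* sufficiently small $\varepsilon>0$, the Hamiltonian $\frac12|y|^2+\varepsilon f(x)$ has an orbit that is $\rho$-dense in the energy level $\frac12$. This proves Arnold's diffusion conjecture for these systems in the analytic category.

## 1. Introduction

Let $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$ with $n\ge3$, and let
$$H_\varepsilon(x,y)=\tfrac12|y|^2+\varepsilon f(x).$$
Following his example [A], Arnold conjectured that a typical small perturbation of an integrable system has orbits joining arbitrary neighbourhoods of two tori $y=y'$, $y=y''$ in the same component of an energy level (see [CX, §1]). The system $H_\varepsilon$ belongs to the *a priori stable* case, where the unperturbed system has no hyperbolicity.

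### Previous results

In the smooth category, with convex integrable part, the conjecture is known in the *cusp-residual* sense announced by Mather.

- For two and a half or three degrees of freedom it is due to Cheng [C], Kaloshin–Zhang [KZ] and Marco [Mar].
- In any dimension, Bernard–Kaloshin–Zhang [BKZ] obtained a drift of size independent of $\varepsilon$. Cheng–Xue [CX] obtained orbits visiting prescribed balls, for $C^r$ perturbations or potentials with $7\le r\le\infty$.

For a typical perturbation, these results give diffusion for a generic set of small $\varepsilon$, not for all small $\varepsilon$.

In the analytic category, generic diffusion is known when hyperbolicity is present from the start: see Gelfreich–Turaev [GT], Chen–de la Llave [CL] and Delshams–Zhang [DZ]. Fayad–Paradela–Saprykina–Seara [FPSS] construct specially designed analytic perturbations of integrable systems that diffuse. The generic analytic a priori stable problem is described in [DZ] as "wide open". I know of no result on it, even for a small drift independent of $\varepsilon$.

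### Results

For a trigonometric polynomial $g$ put $|g|_s=\sum_k|g_k|e^{s|k|_1}$. Call a Banach space $\mathcal X$ of real functions *admissible* if:

- it embeds continuously in $C^3(\mathbb T^n)$;
- it contains the trigonometric polynomials;
- $\|g\|_{\mathcal X}\le C|g|_s$ for these, for some $C,s>0$.

The main example is the space $C^\omega_s$ of real functions holomorphic on $\{|\operatorname{Im}x_i|<s\}$ and continuous up to the boundary, with the sup norm. Trigonometric polynomials are dense in it.

**Theorem A.** *Let $n\ge3$. Let $\mathcal X=C^\omega_s$, or any admissible space in which trigonometric polynomials are dense. There is a residual set of $f\in\mathcal X$ with the following property. For every $\rho>0$ there is $\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$, the level $\{H_\varepsilon=\frac12\}$ contains an orbit that is $\rho$-dense in it.*

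The theorem is new in two respects: it holds in the analytic category, and it excludes no small value of $\varepsilon$. The second point is new even for $\mathcal X=C^r$.

The next result also covers non-separable spaces, such as the space with norm $\sup_k|f_k|e^{s|k|_1}$ used by Biasco and Chierchia [BC].

**Theorem B.** *Let $n\ge 3$ and let $\mathcal X$ be any admissible space. For a residual set of $f\in\mathcal X$ and every rational 2-plane $\Pi$, there is a finite set $Z\subset\Pi\cap S^{n-1}$ with the following property. If $y',y''$ lie in the same component of $(\Pi\cap S^{n-1})\setminus Z$, then for all small $\varepsilon>0$ an orbit of energy $\frac12$ goes from an $O(\sqrt\varepsilon)$-neighbourhood of $\{y=y'\}$ to one of $\{y=y''\}$.*

We do not treat general convex integrable parts or perturbations depending on $y$, and we do not estimate diffusion times.

### Method

In [BC], one controls the secular dynamics at all resonances at once through the Fourier projections of the potential, using high modes as large as analyticity permits. We also work with these projections, and two of our steps resemble that approach.

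In §6, one small trigonometric polynomial prescribes the projections at every resonance of a dense network. It confines the Aubry sets to very thin tubes.

In §4, high-degree polynomials in one resonant angle replace bump functions. On a thin tube such a polynomial is smaller than a high power of its size away from the tube. A Hölder estimate for the Peierls barrier then suffices for a pigeonhole argument that covers all cohomology classes, and hence all $\varepsilon$, simultaneously.

Other ideas are borrowed as follows.

- Section 3 adapts Mather's connecting mechanism [M] and Bernard's pseudographs [B1], together with Fathi's use of coverings and Cheng's idea of going around a strong resonance [C].
- Section 4 is related to the parameter counts of Cheng–Yan [CY] and of [GT]. Its first application is a version of the Bernard–Contreras theorem [BCo].
- Perturbations vanishing on prescribed tori go back to [A].

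The proofs rely only on the standard facts listed next.

## 2. Weak KAM theory

Rescaling $y$ and time turns $\{H_\varepsilon=\frac12\}$ into the level $h=1/(2\varepsilon)$ of $H=\frac12|y|^2+f(x)$. We work with $H$ at high energy.

Let $M$ be a flat torus, $f\in C^3(M)$, and $\alpha=\alpha_f$ Mather's function. For a cohomology class $c$, identified with a vector, put
$$A_c(\gamma)=\int\Big(\tfrac12|\dot\gamma|^2-c\cdot\dot\gamma-f(\gamma)+\alpha(c)\Big)dt .$$
A function $u$ is *dominated* if its increment along every curve is at most $A_c$. A curve is *calibrated* by $u$ if equality holds on its compact subintervals.

A *$c$-solution* is a dominated function such that every point is the end of a calibrated curve defined on $(-\infty,0]$, called a backward ray. *Forward solutions* are defined symmetrically.

A *line* of a solution $u$ is a calibrated curve defined on $\mathbb R$. Lines are counted up to time shift. Their union is the compact set $I(u)$, and the Mañé set is $\mathcal N(c)=\bigcup_uI(u)$. We write $\mathcal G(u)=\{(x,c+du(x)):du(x)\text{ exists}\}$.

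The Peierls barrier $B_c(x,x')$ is the $\liminf$, as $t\to\infty$, of the least action from $x$ to $x'$ in time $t$. The Aubry set is $\mathcal A(c)=\{a:B_c(a,a)=0\}$. Its *static classes* are defined by the relation $B_c(a,a')+B_c(a',a)=0$.

The following facts are standard [F, B1, B2, CP].

**(W1)** The function $\alpha$ is convex, $\min\alpha=\alpha(0)=\max f$, and $|\alpha(c)-\frac12|c|^2|\le\max|f|$. The number $-\alpha(c)$ is the minimum of $\int(\frac12|v|^2-c\cdot v-f)$ over closed probability measures. Solutions exist, and $\alpha(c)$ is the only constant for which they do. Finite-valued infima of solutions are solutions. Limits of $c_j$-solutions with $c_j\to c$ are $c$-solutions, and $\mathcal N(c)$ is upper semicontinuous.

**(W2)** Solutions are semiconcave and Lipschitz. Calibrated curves are orbits of energy $\alpha(c)$. Their velocity is $c+du$ wherever $du$ exists, which includes their interior points. For $x\in I(u)$,
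$$|u(x+\xi)-u(x)-du(x)\cdot\xi|\le C|\xi|^2,$$
and $du$ is Lipschitz on $I(u)$. The constants depend only on $M$ and $\|f\|_{C^2}$. They do not depend on $c$, because $c$ does not enter the second derivatives of the Lagrangian. Symmetric statements hold for forward solutions.

**(W3)** $B_c(x,\cdot)$ is a solution, $-B_c(\cdot,x)$ is a forward solution, and
$$u=\min_{a\in\mathcal A(c)}\big(u(a)+B_c(a,\cdot)\big)\quad\text{for every solution }u.$$
For fixed $c$, a curve has action at least $B_c(\text{endpoints})-o(1)$, uniformly as its duration tends to infinity.

**(W4)** $\mathcal A(c)$ is a nonempty compact union of lines that are calibrated by every dominated function. A calibrated curve meeting $\mathcal A(c)$ lies in it. Each static class is compact, invariant and chain transitive within $\mathcal A(c)$, and carries a minimizing measure. The difference of two dominated functions is constant on each static class.

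**(W5)** The limit set of a calibrated ray lies in one static class. If a curve calibrated by $u$ goes from the class of $a$ to the class of $a'$, then at each of its points $z$,
$$B_c(a,z)=u(z)-u(a),\qquad B_c(z,a')=u(a')-u(z).$$
Hence a cycle of such curves lies in $\mathcal A(c)$, and $\mathcal N(c)=\mathcal A(c)$ if there is only one static class. For a solution $u$ and a forward solution $u^+$, the minimum set of $u-u^+$ is a union of lines of $u$.

**(W6)** On a finite cover, $\alpha$ is unchanged and the Aubry set is the preimage of the Aubry set. The barrier on the base is the minimum of the barriers between lifts.

## 3. Changing the cohomology class

Fix $f$ and $h>\max f$. Let $R\subset\{H=h\}$ be closed and forward invariant. Define
$$C(R)=\{c:\ \alpha(c)=h,\ \mathcal G(u)\subset R\text{ for some $c$-solution $u$ on }\mathbb T^n\}.$$
This set is closed. Indeed, normalized solutions form a compact family. If $u_j\to u$, $x_j\to x$ and the derivatives exist, semiconcavity gives $du_j(x_j)\to du(x)$.

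We now prove two openness properties. Lifts to covers keep their names.

### 3.1 Windows

Let $M=\mathbb R^n/\Lambda$ be a finite cover of $\mathbb T^n$, let $\Lambda_0\subset\Lambda$ be a subgroup, and put $\hat M=\mathbb R^n/\Lambda_0$. Suppose that $c_j\to c$, that
$$\alpha(c_j)=\alpha(c)=h>\alpha(c^\circ),$$
and that $c_j-c$ and $c^\circ-c$ are orthogonal to $\Lambda_0$.

Let $u^\circ$ be a $c^\circ$-solution and put $\kappa=h-\alpha(c^\circ)$. For $\gamma:[0,t]\to\hat M$, domination gives
$$A_c(\gamma)\ge\kappa t+\big[u^\circ(x)-(c-c^\circ)\cdot x\big]_{\gamma(0)}^{\gamma(t)},\tag{1}$$
and likewise for $c_j$. So if $u$ is a $c$-solution on $M$, the function
$$\Theta(x)=(c-c^\circ)\cdot x+u(x)-u^\circ(x)\qquad(x\in\hat M)$$
increases at rate at least $\kappa$ along $u$-calibrated curves.

A *window* for $u$ is a set $\overline O\cap\{\Theta=\theta\}$, with $O\subset\hat M$ bounded and open, such that

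- $I(u)\cap\partial O\cap\{\Theta=\theta\}=\emptyset$, and
- the part of $\mathcal G(u)$ over $O$ lies in $R$.

For a nonempty finite union $\mathcal K$ of windows, define a $c_j$-solution on $M$ by
$$V_j(x)=\min_{z\in\mathcal K}\big(u(z)+(c-c_j)\cdot z+B_{c_j}(z,x)\big).$$

**Lemma 3.1.** *Let $V_j$ be differentiable at $x_j$. Suppose that $B_{c_j}(\cdot,x_j)\to\beta$ uniformly and that $\min_{\mathcal K}(u+\beta)=\min_M(u+\beta)$. Then $(x_j,c_j+dV_j(x_j))\in R$ for large $j$.*

The functions $B_{c_j}(\cdot,x_j)$ are bounded and equi-Lipschitz, so they always have convergent subsequences.

*Proof.* Suppose the conclusion fails along a subsequence. For a curve in $\hat M$ from $z\in\mathcal K$ to $\hat x$, put
$$F_j(\gamma)=u(z)+(c-c_j)\cdot z+A_{c_j}(\gamma)=u(z)+A_c(\gamma)+(c-c_j)\cdot\hat x .$$

Fix $j$. There are curves from $\mathcal K$ to lifts of $x_j$ whose durations tend to infinity and for which $F_j\to V_j(x_j)$. By (1), their endpoints tend to infinity in $\hat M$.

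Replace each curve by a minimizer of $F_j$ among curves of any duration from $\mathcal K$ to the same endpoint. Minimizers exist by (1) and Tonelli's theorem, and they are orbits of energy $h$. Their durations therefore tend to infinity, and by (W3) we still have $F_j\to V_j(x_j)$.

Again by (W3), any limit of their last unit-time pieces is calibrated by $V_j$. So their final velocities tend to $c_j+dV_j(x_j)$. Since $R$ is closed, these minimizers eventually end outside $R$.

For each $j$ choose such a minimizer $\gamma_j$, ending outside $R$ and starting at time $0$ at $z_j\in\mathcal K$. Take it so long that
$$u(z_j)+(c-c_j)\cdot z_j+A_{c_j}(\gamma_j|_{[0,t]})+B_{c_j}(\gamma_j(t),x_j)\le V_j(x_j)+\tfrac1j\qquad(0\le t\le j).$$
Along a subsequence, all $z_j$ lie in one window $\overline O\cap\{\Theta=\theta\}$, and $\gamma_j$ converges to an orbit $\gamma$ starting at $z$. Then
$$u(z)+A_c(\gamma|_{[0,t]})+\beta(\gamma(t))\le\min_M(u+\beta)\le u(\gamma(t))+\beta(\gamma(t)).$$
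So $\gamma$ is calibrated by $u$. Together with a backward ray it forms a line. Hence $z\in I(u)$, and therefore $z\in O$.

Let $\zeta_j$ be a backward ray of $u$ ending at $z_j$. For a small fixed $t_0$ and large $j$, the curve formed by $\zeta_j|_{[-t_0,0]}$ and $\gamma_j|_{[0,t_0]}$ lies in $O$. It starts in $\{\Theta<\theta\}$ and ends in $\{\Theta>\theta\}$.

Suppose it has a corner. Then a nearby curve in $O$ with the same endpoints has smaller action. That curve crosses the window at some point $z'$. By domination, its part $\gamma'$ after $z'$ satisfies
$$u(z')+A_c(\gamma')<u(z_j)+A_c(\gamma_j|_{[0,t_0]}).$$
This contradicts the minimality of $\gamma_j$.

Thus $\gamma_j$ continues the orbit $\zeta_j$, which passes through $\mathcal G(u)$ over $O$. So $\gamma_j$ lies in $R$, a contradiction. ∎

### 3.2 Junctions

For a rational subspace $E$, let $T_E\subset\mathbb T^n$ be the corresponding subtorus. For a rational direction $v$ write $T_v=T_{\mathbb Rv}$, and let $\pi_v:\mathbb T^n\to\mathbb T^n/T_v$ be the projection.

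Let $X\subset\mathbb T^n/T_v$ be a finite union of closed geodesics. A *collar* of $X$ is an open neighbourhood with a retraction onto $X$ that moves points by less than the injectivity radius. Collars exist because $X$ is a finite graph.

**Proposition 3.2.** *Let $c\in C(R)$. Suppose that $\pi_v\mathcal N(c)$ lies in a collar, and that $\alpha(c^\circ)<h$ for some $c^\circ$ with $c^\circ\cdot v=c\cdot v$. Then $C(R)$ contains a neighbourhood of $c$ in $\{c':\alpha(c')=h,\ c'\cdot v=c\cdot v\}$.*

*Proof.* Let $u$ be a $c$-solution with $\mathcal G(u)\subset R$. Take $M=\mathbb T^n$ and $\Lambda_0=\mathbb Rv\cap2\pi\mathbb Z^n$. The projection $\hat M\to v^\perp$ is proper. Every lifted line of $u$ meets $\mathcal L=I(u)\cap\{\Theta=0\}\subset\hat M$ exactly once.

For $z\in\mathcal L$, project the line through $z$ to $v^\perp$ and retract it onto the lifted graph $\tilde X$. This gives a path $p_z$ depending continuously on $z$. The quantity $(c-c^\circ)\cdot p_z(t)$ differs from the value of $\Theta$ on the line by a bounded amount. It therefore tends to $\pm\infty$ as $t\to\pm\infty$, uniformly in $z$.

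Let $e$ be an edge of $\tilde X$. Outside a bounded time interval independent of $z$, the path $p_z$ avoids $e$. Let $n_e(z)$ be its algebraic number of traversals of $e$. This is the degree of the loop obtained by collapsing the rest of $\tilde X$ to a point. The function $n_e$ is locally constant on $\mathcal L$ and has compact support.

For every $z$, some $n_e(z)$ is nonzero, because $p_z$ crosses a generic level set of $(c-c^\circ)\cdot x$ with algebraic count one. So the compact open sets $\{n_e\ne0\}$ cover $\mathcal L$.

By compactness of $I(u)\subset\mathbb T^n$, a finite union $\mathcal L_0$ of these sets meets a lift of every line of $u$. Choose a bounded open $O\supset\mathcal L_0$ with $\overline O\cap\mathcal L=\mathcal L_0$. Then $\mathcal K=\overline O\cap\{\Theta=0\}$ is a window.

Let $c_j\to c$ in the set in the statement. For any limit $\beta$ of functions $B_{c_j}(\cdot,x_j)$, the function $-\beta$ is a forward solution. By (W5), $u+\beta$ is minimal along a whole line of $u$, and hence at a point of $\mathcal K$. Lemma 3.1 now gives $\mathcal G(V_j)\subset R$ for large $j$. ∎

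### 3.3 Thin tubes

Fix a rational 2-plane $\Pi$, a torus $T=q+T_\Pi$, and a primitive vector $k\in\Pi^\perp\cap\mathbb Z^n$. Put
$$w(x)=\sin^2\frac{k\cdot(x-q)}2,\qquad M=\mathbb R^n/\{x\in2\pi\mathbb Z^n:k\cdot x\in4\pi\mathbb Z\}.$$
Then $M$ is a double cover of $\mathbb T^n$. Let $\tau$ be its deck transformation.

For small $r<\frac12$, the open $r$-neighbourhood of $T$ is an embedded tube in $\{w<\frac12\}$. It lifts to two tubes $N_0,N_1\subset M$, and every curve from one to the other meets $\{w=1\}$. Write $\xi=\xi^\parallel+\xi^\perp\in\Pi\oplus\Pi^\perp$.

**Definition.** The pair $(f,c)$ is *$r$-thin* if the following hold on $M$.

- **(T1)** $\alpha(c)>\max f$ and $\mathcal A(c)\subset N_0\cup N_1$.
- **(T2)** If $a\in\mathcal A(c)$ and $x$ lie in the same tube, then $B_c(a,x)\le B_c(a,\tau x)$ and $B_c(x,a)\le B_c(x,\tau a)$.
- **(T3)** There is $L$ with the following property for all $m\in\mathbb N$. Suppose two lines of one solution have lifts $\gamma,\gamma'$ to $\mathbb R^n$ that stay within $r$ of the same lift of $T$ for $|t|\le mL$. Then $\xi=\gamma(0)-\gamma'(0)$ satisfies $|\xi^\perp|\le|\xi^\parallel|+2^{-m}$.

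An *excursion* is a line on $M$, of any $c$-solution, that meets $\{w>\frac12\}$.

**Proposition 3.3.** *Let $c\in C(R)$ be $r$-thin, with finitely many static classes on $M$ and finitely many excursions. Let $c_j\to c$ be $r$-thin classes with $\alpha(c_j)=h$. Then $c_j\in C(R)$ for large $j$.*

*Proof.* Let $u_0$ be a $c$-solution on $\mathbb T^n$ with $\mathcal G(u_0)\subset R$. On $M$ define the solution
$$u=\min_{a\in\mathcal A(c)\cap N_0}\big(u_0(a)+B_c(a,\cdot)\big).$$
By (W3) and (T2), $u=u_0$ on $N_0$. By chain transitivity, each static class lies in one tube. Call a line of $u$ a *transition* if it goes from a class in $N_0$ to a class in $N_1$. Transitions are excursions, so there are finitely many.

**Claim.** *Let $a_j\in\mathcal A(c_j)\cap N_1$ and suppose $\beta_j=B_{c_j}(\cdot,a_j)\to\beta$. Then $F=u+\beta$ is minimal along some transition.*

The function $-\beta$ is dominated. So if $u(z)=u_0(a)+B_c(a,z)$, then $F(a)\le F(z)$. Thus $F$ is minimal at some $a\in\mathcal A(c)\cap N_0$.

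Let $\zeta_j$ go from $a$ to $a_j$ with $c_j$-action at most $\beta_j(a)+1/j$, and then follow the Aubry line of $a_j$ forever. It is calibrated by $-\beta_j$ up to a total error $1/j$, and it eventually stays in $N_1$.

Call a static class $S$ of $c$ *visited* if $F|_S=\min F$ and, along a subsequence, $\zeta_j(t_j)\to S$ for some times $t_j$. The class of $a$ is visited.

Suppose $S\subset N_0$ is visited. Take a compact neighbourhood $D\subset N_0$ of $S$ with $D\cap\mathcal A(c)=S$. Let $t_j'$ be the first time after $t_j$ at which $\zeta_j$ meets $\partial D$. A subsequence of $\zeta_j(t'_j+\cdot)$ converges to a curve $\zeta$ calibrated by $-\beta$, with $\zeta(0)\notin\mathcal A(c)$.

We have $t_j'-t_j\to\infty$, since otherwise $\zeta$ would meet $S$, contrary to (W4). So $\zeta$ is defined on $\mathbb R$ and is backward asymptotic to $S$. The function $F$ is nonincreasing along $\zeta$ and tends to $\min F$ at $-\infty$. Hence $F=\min F$ on $\zeta$, and $\zeta$ is a line of $u$. Its forward limit class is again visited.

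Repeat this step. By (W5) no class occurs twice, so we eventually reach a class in $N_1$. The last line is the required transition. This proves the Claim.

Now take $\Lambda_0=0$ and $c^\circ=0$. On a lift of each transition choose a point $z$ over $N_1$. By (W4), $z\notin\mathcal A(c)$.

The point $z$ is isolated in $I(u)\cap\{\Theta=\Theta(z)\}$. Indeed, the lines through nearby points of this set are lifts of excursions. There are finitely many excursions, and each comes near the projection of $z$ only during a bounded time interval. So only finitely many lifts are involved, and each meets the level set once.

Since $u$ is differentiable at $z$, backward rays from points near $z$ follow the transition back into $N_0$, where $u=u_0$. So $\mathcal G(u)$ lies in $R$ near $z$. A small ball around $z$ therefore defines a window over $N_1$. Let $\mathcal K$ be the union of these windows.

By the Claim and Lemma 3.1, for large $j$ the part of $\mathcal G(V_j)$ over the $1/j$-neighbourhood of $\mathcal A(c_j)\cap N_1$ lies in $R$.

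By (W3),
$$B_{c_j}(z,x)=\min_{a\in\mathcal A(c_j)}\big(B_{c_j}(z,a)+B_{c_j}(a,x)\big).$$
Together with (T2), this gives $B_{c_j}(z,x)\le B_{c_j}(z,\tau x)$ for all $z,x\in N_1$. So $\min(V_j,V_j\circ\tau)$ equals $V_j$ on $N_1$.

This minimum descends to a $c_j$-solution on $\mathbb T^n$ whose graph lies in $R$ over a neighbourhood of $\mathcal A(c_j)$. Every backward ray enters that neighbourhood, so the whole graph lies in $R$. ∎

## 4. Generic finiteness for all classes at once

In this section $\mathcal X$ is any admissible space.

### 4.1 A pigeonhole lemma

Let $w:\mathbb T^n\to[0,1]$ be a trigonometric polynomial. Put
$$G=(|w|_s+|1-w|_s)^2\ge1,\qquad w_0=\tfrac14(4G)^{-3}.$$
Let $\mathcal Z$ be any set of triples $(f,p,b)\in\mathcal X\times\mathbb R^d\times\mathbb R$. For two triples put
$$\delta=|p-p'|+\sup_{\{w\le w_0\}}|f-f'|,$$
where a supremum over the empty set is $0$.

A finite positive measure $\nu$ on $\mathbb T^n$ *supports* $(f,p,b)\in\mathcal Z$ if, for some $C$,
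$$b'\le b-\int(f'-f)\,d\nu+C\sqrt\delta\tag{2}$$
for all $(f',p',b')\in\mathcal Z$ with $\delta+\|f'-f\|\le1/C$.

Call a triple *degenerate* if, for every $K$, it has supporting measures $\nu_0,\dots,\nu_K$ such that each $\operatorname{supp}\nu_i$ contains a point of $\{w>\frac12\}$ lying in none of the other supports.

**Lemma 4.1.** *The potentials that occur in degenerate triples form a meagre subset of $\mathcal X$.*

*Proof.* Fix $K$ with $2^K>(4G)^{3d}$. By countability it suffices to fix an integer $C$ and rational balls $D_i'\Subset D_i\Subset\{w>\frac12\}$, $1\le i\le K$, and to prove that the following set $\mathcal B$ is nowhere dense.

The set $\mathcal B$ consists of the potentials having a triple with $|p|\le C$ and measures $\nu_0,\dots,\nu_K$ of mass at most $C$ that satisfy (2) with constant $C$, as well as
$$\nu_i(D_i')\ge1/C,\qquad\nu_l(D_i)=0\quad(l\ne i).$$

Choose trigonometric polynomials $Q_i\ge0$ with $Q_i\ge1$ on $D_i'$ and $Q_i\le1/(8KC^2)$ outside $D_i$. Define
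$$\chi_N=\sum_{l=N}^{2N}\binom{2N}{l}w^l(1-w)^{2N-l}.$$
Then
$$0\le\chi_N\le1,\qquad\chi_N\le(4w)^N,\qquad|\chi_N|_s\le G^N.$$
By the law of large numbers, $\chi_N\ge\frac12$ on all the $D_i$ for large $N$.

Put $\eta=(4G)^{-N}$. For $m\in\{1,\dots,2^N\}^K$ put
$$P_m=\eta\,\chi_N\sum_{i=1}^Km_iQ_i .$$
As $N\to\infty$, uniformly in $m$,
$$\|P_m\|=O(2^{-N}),\qquad\sup_{\{w\le w_0\}}|P_m|=O(\eta^3).$$

Suppose $\mathcal B$ is dense near some $f$. For large $N$ choose $f_m\in\mathcal B$ with $\|f_m-f-P_m\|\le\eta^3$, with associated data $p_m,b_m,\nu_i^m$.

There are $2^{NK}$ indices $m$. The ball $\{|p|\le C\}$ is covered by $O((4G)^{3dN})$ sets of diameter $\eta^3$. So $|p_m-p_{m'}|\le\eta^3$ for some $m\ne m'$. For these two triples $\delta=O(\eta^3)$.

After exchanging $m$ and $m'$ if necessary, choose $i$ with
$$m_i'-m_i=\Delta:=\max_l|m_l'-m_l|\ge1.$$
Apply (2) to $\nu_i^m$, then in the opposite direction to $\nu_0^{m'}$, and add. This gives
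$$\int(f_{m'}-f_m)\,d\nu_i^m-\int(f_{m'}-f_m)\,d\nu_0^{m'}\le O(\eta^{3/2}).$$
By the choice of the $Q_l$, the left side is at least
$$\eta\Delta\Big(\frac1{2C}-\frac1{8C}-\frac1{8C}\Big)-O(\eta^3)\ge\frac{\eta}{4C}-O(\eta^3).$$
This is a contradiction for large $N$. ∎

### 4.2 Short curves

Return to the setting of §3.3.

**Lemma 4.2.** *Let $(f,c)$ be $r$-thin. Let $\gamma$ be a line on $M$ from the class of $a_-$ to the class of $a_+$, with $\gamma(t)\in N_0\cup N_1$ for $|t|\ge t_\gamma$. Then there is $C$ such that, for all small $\sigma>0$, some curve $\zeta$ from $a_-$ to $a_+$ has these properties:*

- *it consists of $\gamma|_{[-t_\gamma,t_\gamma]}$ and two pieces in $N_0\cup N_1$;*
- *its speed is at most $C$ and its duration is at most $C/\sigma$;*
- *$A_c(\zeta)\le B_c(a_-,a_+)+C\sigma$.*

*Proof.* Let $\gamma$ be a line of $u$, and let $\phi^t$ be the Lipschitz flow on $I(u)$. We construct the piece from $\gamma(t_\gamma)$ to $a_+$. The other piece is symmetric.

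The set $Y=\mathcal A(c)\cup\gamma([t_\gamma,\infty))$ is a compact, forward invariant subset of $N_0\cup N_1$. Apply (T3) with $m=\lceil\log_2(1/\sigma)\rceil$. Outside an arc of $\gamma$ of length $O(m)$, two points of $Y$ in one tube whose projections to $T$ are $\sigma$-close are themselves $3\sigma$-close. So every $\sigma$-separated subset of $Y$ has $O(\sigma^{-2})$ points.

Choose a maximal set $Y_0\subset Y$ such that the segments $\phi^{[0,1]}z$, $z\in Y_0$, are pairwise more than $\sigma$ apart. Since $\alpha(c)>\max f$, these segments have diameters bounded below. Each therefore contains at least $\mathrm{const}/\sigma$ points that are $\sigma$-separated. Hence $|Y_0|=O(1/\sigma)$. By maximality, every orbit segment in $Y$ of duration $2$ passes within $O(\sigma)$ of $\phi^1Y_0$.

By (W4) and (W5), there are pseudo-orbits in $Y$ from $\gamma(t_\gamma)$ to $a_+$ with arbitrarily small and arbitrarily rare jumps. Recording the passages of one of them near $\phi^1Y_0$, we obtain points
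$$z_0=\gamma(t_\gamma),\qquad z_1,\dots,z_{l-1}\in\phi^1Y_0,\qquad z_l=a_+$$
and times $t_i\in[1,6]$ such that $\xi_i=z_{i+1}-\phi^{t_i}z_i=O(\sigma)$. After deleting loops, $l\le|Y_0|+1=O(1/\sigma)$.

Join $z_i$ to $z_{i+1}$ by the curve $t\mapsto\phi^tz_i+(t/t_i)\xi_i$. For small $\sigma$ it stays in the tubes. By the first variation formula and (W2), its action is
$$u(\phi^{t_i}z_i)-u(z_i)+du(\phi^{t_i}z_i)\cdot\xi_i+O(\sigma^2)=u(z_{i+1})-u(z_i)+O(\sigma^2).$$
Summing over all pieces,
$$A_c(\zeta)\le u(a_+)-u(a_-)+O(\sigma)\le B_c(a_-,a_+)+O(\sigma).\qquad∎$$

**Proposition 4.3.** *Fix $T$, $k$ and $w$ as in §3.3. Let $r$ be so small that $w\le w_0$ on the tubes. For $f$ outside a meagre subset of $\mathcal X$, every $r$-thin pair $(f,c)$ has finitely many static classes on $M$ and finitely many excursions.*

*Proof.* *Static classes.* Apply Lemma 4.1 with the constant $1$ in place of $w$, to the set of all triples $(f,c,-\alpha_f(c))$. By the variational formula in (W1), the projection of any minimizing measure satisfies (2).

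The static classes on $M$ are permuted by $\tau$, so their projections to $\mathbb T^n$ are equal or disjoint. If there are infinitely many, we get infinitely many minimizing measures with disjoint projected supports. The triple is then degenerate.

*Excursions.* Apply Lemma 4.1 with the given $w$, to the set of all triples with
$$p=(c,\alpha_f(c),a_-,a_+)\in\mathbb R^{3n+1},\qquad b=B_c(a_-,a_+).$$
Here $a_\pm\in\mathbb R^n$ represent points of $\mathcal A(c)$, and the barrier is taken on $M$.

Let $\gamma$ be as in Lemma 4.2. Let $\nu$ be the image in $\mathbb T^n$ under $\gamma$ of Lebesgue measure on $[-t_\gamma,t_\gamma]$. Denote the objects of a second triple by primes. The function $B'_{c'}(a'_-,\cdot)$ is a Lipschitz solution vanishing at $a_-'$. Hence
$$b'\le A'_{c'}(\zeta)+C\delta\le b+C\sigma-\int(f'-f)\,d\nu+C\delta/\sigma .$$
Take $\sigma=\sqrt\delta$, or let $\sigma\to0$ if $\delta=0$. This shows that $\nu$ supports the triple.

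Now suppose a thin pair has finitely many static classes and infinitely many excursions. Then infinitely many excursions have the same two limit classes. Their projections to $\mathbb T^n$ are geodesics of the Jacobi metric $2(\alpha(c)-f)|dx|^2$, and at most four excursions give the same unoriented geodesic.

Compact arcs of distinct geodesics have only finitely many common points, and every excursion contains an arc in $\{w>\frac12\}$. So the triple is degenerate. ∎

## 5. Averaging

For a nonzero rational subspace $E$, let
$$f_E(x)=\sum_{k\perp E}f_ke^{ik\cdot x}$$
be the average of $f$ along $T_E$. For hyperplanes $E$ these are the Fourier projections of [BC].

We say that $(f_j,c_j)$ has *limit* $(f_*,E,\bar c)$ if $f_j\to f_*$ in $\mathcal X$ and $c_j=\omega_j+\bar c_j\in E\oplus E^\perp$, where
$$\bar c_j\to\bar c,\qquad|k\cdot\omega_j|\to\infty\quad\text{for every }k\in\mathbb Z^n\setminus E^\perp.$$
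The *slow system* has potential $(f_*)_E$ on $\mathbb T^n/T_E$ and class $\bar c$. Let $\bar\alpha$ be its Mather function.

**Lemma 5.1.** *In this situation $\alpha_{f_j}(c_j)-\frac12|\omega_j|^2\to\bar\alpha(\bar c)$. Moreover, along subsequences:*

1. *Normalized solutions $u_j$ converge uniformly to a solution $u$ of the slow system. The same holds for forward solutions.*
2. *If $\gamma_j$ is a line of $u_j$, then $\gamma_j(t)-t\omega_j$ converges locally uniformly to a curve $z(t)$ that projects to a line of $u$.*
3. *For continuous $g$, we have $g(\gamma_j(t))\to g_E(z(t))$ weakly on bounded time intervals.*

*The same holds on finite covers.*

*Proof.* The paths $t\mapsto t\omega_j$ equidistribute in $T_E$ on every fixed time interval. So $g(z_j(t)+t\omega_j)\to g_E(z(t))$ weakly whenever $z_j\to z$ uniformly. This gives (3), once (2) is known.

For $\gamma=z+t\omega_j$ we have
$$A_{c_j}(\gamma)=\int\Big(\tfrac12|\dot z|^2-\bar c_j\cdot\dot z-f_j(\gamma)+\alpha_j\Big)dt,\qquad\alpha_j=\alpha_{f_j}(c_j)-\tfrac12|\omega_j|^2 .$$
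By (W1) and (W2), we may assume that $\alpha_j\to\alpha_*$ and $u_j\to u$.

Taking $z$ constant gives $u_j(x+t\omega_j)-u_j(x)\le Ct$. Every element of $T_E$ is a limit of points $t_j\omega_j$ with $0\le t_j\to0$. So $u$ is $T_E$-invariant.

Taking any fixed $z$ shows that $u$ is dominated for the slow system with constant $\alpha_*$.

On calibrated curves, $\dot z_j=\bar c_j+du_j$ is bounded. So backward rays and lines have limits, and these are calibrated by lower semicontinuity. Projecting to $E^\perp$ does not increase the action. Thus $u$ is a solution, and $\alpha_*=\bar\alpha(\bar c)$ by (W1). ∎

Let $T=q+T_\Pi$. Call a limit with $E\subset\Pi$ *hyperbolic along $T$* if:

- **(H1)** The slow Aubry set is $T/T_E$, and it is one static class.
- **(H2)** For every slow Aubry line $z$, and every solution in $\mathbb R^n$ of $\ddot\xi=-D^2(f_*)_E(z(t))\,\xi$ with $|\xi^\perp(0)|=1$, there is $t\in\mathbb R$ with $|\xi^\perp(t)|>\max(2,|\xi^\parallel(t)|)$.

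**Proposition 5.2.** *Let $\mathcal D_1\supset\mathcal D_2\supset\cdots$ be sets of pairs $(f,c)$. Suppose every sequence $(f_j,c_j)\in\mathcal D_j$ has a subsequence whose limit is hyperbolic along $T$. Then for every small $r$ there is $j$ such that all pairs in $\mathcal D_j$ are $r$-thin.*

*Proof.* Along such sequences $\alpha_{f_j}(c_j)\to\infty$. By Lemma 5.1, (H1) and (W5), the Mañé sets on $\mathbb T^n$ accumulate only on $T$. So for any $r$, (T1) holds on $\mathcal D_j$ for large $j$.

Conditions (T2) and (T3) persist when $r$ decreases. It therefore suffices to prove each of them on some $\mathcal D_j$ with $r=1/j$.

*(T2).* Suppose that, for all $j$, points $a_j\in\mathcal A(c_j)$ and $x_j$ in the same tube of radius $1/j$ satisfy $B_{c_j}(a_j,\tau x_j)<B_{c_j}(a_j,x_j)$ on $M$.

Let $u_j$ be the barrier from $a_j$ on $\mathbb T^n$, and let $u_j^+$ be any forward solution on $\mathbb T^n$. By (W6),
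$$u_j(x_j)-u_j(a_j)=B_{c_j}(a_j,\tau x_j).$$
Every curve from $a_j$ to $\tau x_j$ meets $\{w=1\}$. So for some $z_j$ in this set,
$$u_j(x_j)-u_j(a_j)\ge u_j(z_j)-u_j(a_j)+u_j^+(x_j)-u_j^+(z_j).$$
In the limit we get $(u-u^+)(z)\le(u-u^+)(x)$ with $x\in T$ and $z\notin T$. But by (H1), (W4) and (W5), the minimum set of $u-u^+$ is exactly $T$. This is a contradiction. The second inequality in (T2) is symmetric.

*(T3).* We claim that the following holds on some $\mathcal D_j$. Let $\gamma,\gamma'$ be lifted lines of one solution that start within $1/j$ of the same lift of $T$, and put $\xi=\gamma-\gamma'$. If $|\xi^\perp(0)|>|\xi^\parallel(0)|$, then
$$|\xi^\perp(t)|>\max\big(2|\xi^\perp(0)|,|\xi^\parallel(t)|\big)\quad\text{for some }|t|\le j.\tag{3}$$

Suppose instead that there is a counterexample $\xi_j$ for each $j$. Then $\xi_j(0)\to0$, and $|\dot\xi_j|\le C|\xi_j|$ by (W2). Moreover
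$$\ddot\xi_j=-\Big(\int_0^1D^2f_j(\gamma_j-\theta\xi_j)\,d\theta\Big)\xi_j .$$
So $\xi_j/|\xi_j^\perp(0)|$ has a subsequence converging in $C^1_{\rm loc}$.

By Lemma 5.1, the coefficient converges weakly to $D^2(f_*)_E(z(t))$. Here $z$ is a slow line that meets the Aubry set, and is therefore an Aubry line. The limit solution contradicts (H2). This proves the claim.

Take $L=j$. In the situation of (T3), if $|\xi^\perp(0)|>|\xi^\parallel(0)|$, we can apply (3) $m$ times. This gives $2^m|\xi^\perp(0)|\le2r\le1$. ∎

## 6. Proof of Theorem A

Fix nonempty open sets $\Omega_1,\dots,\Omega_l\subset S^{n-1}$. We prove that, for $f$ outside a meagre set:

**(∗)** *For all large $h$, some orbit in $\{H=h\}$ has direction $y/|y|$ visiting $\Omega_1,\dots,\Omega_l$ in turn.*

### 6.1 A dense set of model potentials

Start with a nonconstant trigonometric polynomial $f_0$. Its mean only shifts the energy, so we omit it and write
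$$f_0(x)=\sum_\ell U_\ell(\ell\cdot x).$$
The sum is over finitely many pairwise nonparallel primitive vectors $\ell$, and each $U_\ell$ is nonzero with mean zero. After an arbitrarily small change, each $U_\ell$ has a unique maximum point $\theta_\ell$, and $\theta_\ell\in2\pi\mathbb Q$.

Put $Y_\ell=\{x\in\mathbb T^n:\ell\cdot x=\theta_\ell\}$. Call the hyperplanes $\ell^\perp$ *walls*, and the components of their complement *chambers*.

**The network.** For each pair of adjacent chambers, choose a rational direction $v$ in their common face that lies on only one wall $\ell^\perp$. Call $v$ a *wall point*. Join the two chambers by a short great-circle arc through $v$, with rational endpoints, in the plane $\operatorname{span}(v,\ell)$. This arc crosses the wall perpendicularly.

Also choose a rational direction off the walls in each $\Omega_i$. Within each chamber, join all chosen directions and arc endpoints by great-circle arcs. This is possible because chambers are convex. The union $\Sigma\subset S^{n-1}$ of all the arcs is connected.

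**Main tori.** Take the planes of the arcs, together with two different rational planes through each arc endpoint. None of these planes lies in a wall. The corresponding tori $T_\Pi$, all passing through $0$, are the *main tori*.

**Auxiliary tori.** Choose an integer $d_0$ such that every component of every intersection $T_\Pi\cap Y_\ell$, with $T_\Pi$ main, contains a point of $\frac{2\pi}{d_0}\mathbb Z^n$. This is possible because $\theta_\ell\in2\pi\mathbb Q$.

For each wall point $v\in\ell^\perp$, choose a basis $v_0,\dots,v_{n-2}$ of the lattice $\ell^\perp\cap\mathbb Z^n$ with $v_0$ parallel to $v$. The *auxiliary tori* of $v$ are the translates of $T_{\operatorname{span}(v_0,v_i)}$, $1\le i\le n-2$, through the points of $Y_\ell\cap\frac{2\pi}{d_0}\mathbb Z^n$. Their union is a connected subset of $Y_\ell$ containing all those points.

A *vertex* is a point of $\Sigma$ lying in two different planes, main or auxiliary. There are finitely many vertices. They include all arc endpoints and wall points, and they cut the arcs into *edges*.

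**The potential.** For a torus $T=q+T_\Pi$, choose a basis $k_1,\dots,k_{n-2}$ of $\Pi^\perp\cap\mathbb Z^n$ and put
$$g_T(x)=\sum_i\big(1-\cos k_i\cdot(x-q)\big).$$
This function is nonnegative and vanishes exactly on $T$. Its Hessian on $T$ is a constant matrix, zero on $\Pi$ and positive definite on $\Pi^\perp$.

Let $W=\prod_Tg_T$, the product being over the distinct main and auxiliary tori. Put
$$f_*=f_0-\mu W,\qquad\mu>0 .$$
Since $\mu$ may be arbitrarily small, these *model potentials* are dense in $\mathcal X$. Fix one.

### 6.2 Its slow systems

The average $W_E$ vanishes at $x$ exactly when $x+T_E$ lies in one of our tori.

For a rational direction $v\in\Sigma$, use the subscript $v$ for $E=\mathbb Rv$. Then $X_v=\{W_v=0\}\subset\mathbb T^n/T_v$ is a union of closed geodesics, one for each torus whose plane contains $v$. Moreover
$$(f_*)_v=U-\mu W_v,$$
where $U=U_\ell(\ell\cdot x)$ at a wall point and $U=0$ otherwise.

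Put $m_v=\max(f_*)_v=\max U$. The maximum set $Z_v$ is a connected union of closed geodesics:

- Off the walls, $Z_v=X_v$, and all its circles pass through $0$.
- At a wall point, $Z_v=X_v\cap\pi_vY_\ell$, which is connected by the choice of the auxiliary tori.

**Lemma 6.1.** *Let $\Pi$ be the plane of an arc through $v$, and let $\bar c\in\Pi\cap v^\perp$.*

*(a) If $\bar\alpha_v(\bar c)>m_v$, the slow Aubry set is the single periodic orbit $T_\Pi/T_v$.*

*(b) If $\bar\alpha_v(\bar c)=m_v$, it is a single static class, containing $Z_v$ and contained in $X_v$.*

*Proof.* At a wall point, $\Pi\cap v^\perp=\mathbb R\ell$. So in all cases $U$ and $\bar c$ define a system with one degree of freedom, in the direction $\Pi\cap v^\perp$. Let $\alpha_1$ be the value of its Mather function. It has a $C^1$ subsolution $\psi=\psi(\ell\cdot z)$, meaning that
$$\tfrac12|\bar c+\nabla\psi|^2+U\le\alpha_1 .$$
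If $U=0$, take $\psi=0$. Then
$$\tfrac12|\dot z|^2-(\bar c+\nabla\psi)\cdot\dot z-(f_*)_v+\alpha_1\ \ge\ \tfrac12|\dot z-\bar c-\nabla\psi|^2+\mu W_v .$$
Hence $\bar\alpha_v(\bar c)\le\alpha_1$. Equality holds because the circle $T_\Pi/T_v$, on which $W_v=0$, carries all motions of the one-dimensional system.

By (W4), Aubry lines are calibrated by $\psi$. So they lie in $X_v$ and move parallel to $\Pi\cap v^\perp$.

In case (a) their speed never vanishes, so each fills a circle of $X_v$ with this direction. The only such circle is $T_\Pi/T_v$.

In case (b) they have energy $\max U$, so each rests at or converges to a point of $Z_v$. The set $Z_v$ lies in one static class, because moving along it and back, arbitrarily slowly, costs arbitrarily little action. ∎

**Vertices.** For a vertex $v$, let $P_v$ be the sum of our planes that contain $v$. Then $\dim P_v\ge3$. Fix a collar $\mathcal O_v$ of $X_v$.

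Suppose $\bar c\in P_v\cap v^\perp$ and $\bar\alpha_v(\bar c)=m_v$. Then $\bar c$ is orthogonal to every circle in $Z_v$. Otherwise, going slowly around that circle in one direction would give a closed curve of negative action.

So $\bar c=0$ off the walls, and $\bar c\in\mathbb R\ell$ at a wall point. By Lemma 6.1(b) and (W5), the slow Mañé set lies in $X_v$. By upper semicontinuity and compactness, there is $\lambda>0$ such that, for every vertex,
$$\bar c\in P_v\cap v^\perp,\quad\bar\alpha_v(\bar c)\le m_v+\lambda\quad\Longrightarrow\quad\text{the slow Mañé set lies in }\mathcal O_v.\tag{4}$$

**Edges.** Let $\Gamma$ be an edge with plane $\Pi$ and endpoints $v_\pm$. Let $\mathcal D_j(\Gamma)$ be the set of pairs $(f,c)$ with
$$\|f-f_*\|<\tfrac1j,\qquad|c|\ge j,\qquad\frac c{|c|}\in\Gamma,\qquad\alpha_f(c)-\tfrac12(c\cdot v_\pm)^2\ge m_{v_\pm}+\lambda .$$

**Lemma 6.2.** *The sets $\mathcal D_j(\Gamma)$ satisfy the hypothesis of Proposition 5.2 with $T=T_\Pi$.*

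*Proof.* Let $(f_j,c_j)\in\mathcal D_j(\Gamma)$. There are two cases.

Suppose first that the distance from $c_j$ to every rational line in $\Pi$ tends to infinity. Then the limit is $(f_*,\Pi,0)$. The potential $(f_*)_\Pi=-\mu W_\Pi$ has the unique maximum point $T/T_\Pi$. This gives (H1).

Otherwise a subsequence has a limit $(f_*,\mathbb Rv,\bar c)$ with $v\in\Gamma$ and $\bar c\in\Pi\cap v^\perp$. If $v=v_\pm$, then $\bar\alpha_v(\bar c)\ge m_v+\lambda$ by Lemma 5.1. If not, then $v$ is not a vertex, and $Z_v=X_v=T/T_v$. In both situations Lemma 6.1 gives (H1).

For (H2), write $W=g_TW'$ and let $Q$ be the Hessian of $g_T$ on $T$. On $T$ we have $D^2W_E=W_E'\,Q$. When $U\neq0$ we have $\ell\in\Pi$. So the linearized equation splits:
$$\ddot\xi^\perp=\mu W_E'(z(t))\,Q\xi^\perp,\qquad\ddot\xi^\parallel=-D^2U(z(t))\,\xi^\parallel ,$$
with $U=0$ if $E=\Pi$.

Solutions of the second equation grow at most linearly. Indeed, each component is either free or satisfies the variational equation of a nonconstant periodic orbit with one degree of freedom, whose multipliers equal $1$.

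The function $W'_E(z(t))$ is periodic and nonnegative. It is not identically zero:

- If $z$ runs around $T/T_v$, this follows from $W'\not\equiv0$ on $T$.
- If $z$ is at rest, then $E=\Pi$ or $v$ is not a vertex. So no other torus has a plane containing $E$, and $W'_E>0$.

Diagonalizing $Q$ gives scalar equations $\ddot\eta=a(t)\eta$ with $a$ periodic, $a\ge0$ and $a\not\equiv0$. Their monodromy matrices have trace greater than $2$. So $|\xi^\perp|$ grows exponentially along a sequence of times tending to $+\infty$ or to $-\infty$. This proves (H2). ∎

### 6.3 Conclusion

Apply Propositions 5.2 and 4.3 to each of the finitely many edges. We obtain $r$, $j$ and a meagre set $\mathcal M$ with the following property. All pairs in each $\mathcal D_j(\Gamma)$ are $r$-thin, and those with $f\notin\mathcal M$ have finitely many static classes and finitely many excursions.

Let $f\notin\mathcal M$ be close to $f_*$, and let $h$ be large. For each vertex put
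$$t_v=\sqrt{2(h-m_v-\lambda)},\qquad J_v=\{c\in P_v:\ \alpha_f(c)=h,\ c\cdot v=t_v\}.$$
By (W1), $c-t_vv$ is uniformly bounded for $c\in J_v$. Apply Lemma 5.1 along sequences with $f\to f_*$ and $h\to\infty$. It gives $\alpha_f(t_vv)-h\to-\lambda$, and every limit $\bar c$ of $c-t_vv$ satisfies $\bar\alpha_v(\bar c)=m_v+\lambda$.

Together with (4), this shows that on a fixed neighbourhood of $f_*$, for all large $h$,
$$\alpha_f(t_vv)<h,\qquad\pi_v\mathcal N(c)\subset\mathcal O_v\quad\text{for all }c\in J_v .$$
In particular, $J_v$ is the boundary of a convex body of dimension $\dim P_v-1\ge2$, so it is connected.

For an edge $\Gamma$, the set $\{c\in\mathbb R_+\Gamma:\alpha_f(c)=h\}$ is an arc. Its two ends satisfy $c\cdot v_->t_{v_-}$ and $c\cdot v_+>t_{v_+}$ respectively. Its points with $|c\cdot v_\pm|\ge t_{v_\pm}$ have direction close to $v_\pm$. So it contains a subarc $J_\Gamma$ from $J_{v_-}$ to $J_{v_+}$ on which $|c\cdot v_\pm|\le t_{v_\pm}$. For $c\in J_\Gamma$ we have $(f,c)\in\mathcal D_j(\Gamma)$.

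Let $R\subset\{H=h\}$ be closed and forward invariant. The closed set $C(R)$ is relatively open in each $J_v$ by Proposition 3.2, and in each $J_\Gamma$ by Proposition 3.3. These sets are connected, and so is their union $J$. Therefore
$$C(R)\cap J\ne\emptyset\quad\Longrightarrow\quad J\subset C(R).\tag{5}$$

Choose a vertex $v_i\in\Omega_i$ and a class $c_i\in J_{v_i}$. Put $\hat\Omega_i=\{H=h,\ y/|y|\in\Omega_i\}$. By (W2), for large $h$ the graph of every $c_i$-solution lies in the relatively open set $\hat\Omega_i$.

Define $D_1=\hat\Omega_1$. Let $D_{i+1}$ be the intersection of $\hat\Omega_{i+1}$ with the forward orbit of $D_i$. We claim that $\overline{D_i}$ contains the graph of a $c_i$-solution.

This is clear for $i=1$. If it holds for $i$, apply (5) to the closure $R$ of the forward orbit of $D_i$. Then $R$ contains the graph of a $c_{i+1}$-solution, and this graph lies in $R\cap\hat\Omega_{i+1}\subset\overline{D_{i+1}}$. This proves the claim. Hence $D_l\neq\emptyset$, which is (∗).

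So each model potential has a neighbourhood in which (∗) fails only on a meagre set. The models are dense and $\mathcal X$ is separable, so (∗) holds on a residual set. Intersect these residual sets over all finite lists $\Omega_1,\dots,\Omega_l$ taken from a countable base.

Finally, let $f$ lie in this intersection and let $\rho>0$. Choose a finite $\rho/4$-dense set of nonresonant unit vectors. Choose a time in which every orbit of each corresponding linear flow becomes $\rho/4$-dense in $\mathbb T^n$. In the original variables $\dot y=O(\varepsilon)$. So, for small $\varepsilon$, an orbit whose direction visits sufficiently small neighbourhoods of all these vectors is $\rho$-dense in $\{H_\varepsilon=\frac12\}$. By (∗), such an orbit exists for every small $\varepsilon$. ∎

## 7. Proof of Theorem B

Fix $\Pi$. Consider the potentials $f_*$ for which $(f_*)_\Pi$ has a unique, nondegenerate maximum on $\mathbb T^n/T_\Pi$. They are dense in $\mathcal X$: if $f_\Pi$ is maximal on $T=q+T_\Pi$, take $f_*=f-\mu g_T$. For $n=3$, every potential in the class $\mathbb G^3_s$ of [BC] has this property for every $\Pi$.

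For such an $f_*$, the limit $(f_*,\Pi,0)$ is hyperbolic along the maximizing torus $T$. Indeed, the slow Aubry set is a point, $\ddot\xi^\parallel=0$, and $\ddot\xi^\perp=Q\xi^\perp$ with $Q$ positive definite. So Proposition 5.2 applies to
$$\mathcal D_j=\big\{(f,c):\ \|f-f_*\|<\tfrac1j,\ c\in\Pi,\ |k\cdot c|\ge j\text{ for all }k\in\mathbb Z^n\setminus\Pi^\perp\text{ with }|k|_1\le j\big\}.$$

Take $r$ small enough for Propositions 4.3 and 5.2, and let $j$ be the corresponding index. Let $Z$ be the finite set of unit vectors in $\Pi$ orthogonal to one of these $k$.

Let $\Gamma$ be a compact arc in $(\Pi\cap S^{n-1})\setminus Z$ with endpoints $y',y''$. For $f$ near $f_*$ and all large $h$, the arc $J=\{c\in\mathbb R_+\Gamma:\alpha_f(c)=h\}$ consists of $r$-thin classes. For $f$ outside a meagre set, Propositions 4.3 and 3.3 give (5) for this $J$.

By (W1) and (W2), the graphs of the solutions at the two ends of $J$ lie within $O(1)$ of $\{y=\sqrt{2h}\,y'\}$ and $\{y=\sqrt{2h}\,y''\}$. The argument following (5) gives an orbit between such neighbourhoods. After rescaling, they have size $O(\sqrt\varepsilon)$.

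By Banach's category theorem, a locally meagre set is meagre. So the conclusion holds on a residual set for each $\Pi$, and there are only countably many rational planes. ∎
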